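\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\DD}{\mathbb{D}}

\title[Boxed Hall-Littlewood plane partitions]{The arctic curve and Airy limits of boxed Hall-Littlewood plane partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study plane partitions in an $N\times N\times\lfloor cN\rfloor$ box under the Hall-Littlewood weights of Vuleti\'c, with $t\in(0,1)$ fixed. They form an interacting model of lozenge tilings of a hexagon, which is not a Macdonald process. For every $t$ and $c$ we determine the whole arctic curve and prove that its six arcs have GUE Tracy-Widom fluctuations. The curve depends on $t$ and deforms the ellipse of Cohn, Larsen and Propp. At the floor of the box the horizontal slices converge to the Airy line ensemble.

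We write the model as an average of Hall-Littlewood measures with complex parameters, which are sampled from a log-gas on the unit circle. Reflection positivity bounds the averaged quantities in $L^2$, so that only typical parameters have to be analyzed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Preface}

A uniformly random plane partition in a large box, viewed as a lozenge tiling of a hexagon, is frozen outside the inscribed ellipse \cite{CLP}. The frozen boundary fluctuates on the scale $N^{1/3}$ according to the GUE Tracy-Widom law \cite{BKMM}, and the same is known for many other polygons \cite{Pet,AH2}. These results ultimately rest on the determinantal structure of uniform tilings. One expects that an interaction between the lozenges changes the curve but not the fluctuations.

Vuleti\'c \cite{Vul} introduced an interaction of this kind, built from Hall-Littlewood polynomials with parameter $t$. For plane partitions of unrestricted height, weighted also by volume, it defines a Macdonald process \cite{BC}. Dimitrov \cite{Dim} used this to find the limit shape of the bottom slice and its Tracy-Widom fluctuations. He found that neither depends on $t$, and conjectured that the horizontal slices converge to the Airy line ensemble. Borodin \cite{Bor} explained the independence of $t$ by an identity with Schur measures.

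In this paper we put the same interaction on the hexagon. The boxed model is the $q$-boson model with scalar product boundary conditions \cite{Bog,Tsi,Whe}. The bound on the height destroys the Macdonald process structure, and with it the formulas used in \cite{Dim}. The usual monotone couplings are also unavailable for these weights \cite{CD}. To our knowledge the arctic curve has not been determined for any $t>0$.

The closest results for an interacting model in a fixed domain concern the domain-wall six-vertex model. Its arctic curve was established at the ice point in \cite{Agg}, and the recent preprints \cite{Buf,SV1,SV2} treat its limit shape, arctic curve and edge fluctuations for more general weights. Our argument is independent of these works.

\subsection{The measure $\PP$}

Fix $t\in(0,1)$ and $c>0$, and put $C=\lfloor cN\rfloor$. A \emph{boxed plane partition} is an array $\pi=(\pi_{i,j})_{i,j=1}^N$ with entries in $\{0,\dots,C\}$ that is nonincreasing along rows and columns. Its diagonal slices $\lambda(m)=(\pi_{i,j})_{i-j=N-m}$ are interlacing partitions,
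\[
\varnothing=\lambda(0)\prec\lambda(1)\prec\dots\prec\lambda(N)\succ\dots\succ\lambda(2N)=\varnothing .
\]
Write $\lambda'$ for the transposed partition. The path $m\mapsto\lambda_k'(m)$ is the boundary of the $k$-th horizontal slice of $\pi$, and $d_k(\lambda)=\lambda'_k-\lambda'_{k+1}$ is the gap between two such paths. With $(a;t)_n=\prod_{l=0}^{n-1}(1-at^l)$, define for $\nu\prec\lambda$
\[
\psi_{\lambda/\nu}=\prod_{k\ge1:\ d_k(\lambda)=d_k(\nu)-1}\bigl(1-t^{d_k(\nu)}\bigr).
\]
Vuleti\'c's weight (see \cite{Vul} and \cite[Section 2.4]{Dim}) can be written as
\begin{equation}\label{weight}
A_\pi(t)=\prod_{k=1}^{C}(t;t)_{d_k(\lambda(N))}\prod_{m=1}^N\psi_{\lambda(m)/\lambda(m-1)}\,\psi_{\lambda(2N-m)/\lambda(2N-m+1)} .
\end{equation}
We study the probability measure $\PP(\pi)\propto A_\pi(t)$ on boxed plane partitions. At $t=0$ it would be uniform.

The measure is invariant under $m\mapsto 2N-m$, so we only discuss $m\le N$. The tiling has a frozen region at each of the six corners of the hexagon. On slice $m$ the regions on the floor and on the ceiling of the box are delimited by $\lambda_1'(m)$ and $\lambda'_C(m)$. The regions on the walls are delimited by the largest part $\lambda_1(m)$ and the smallest part $\lambda_m(m)$.

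\subsection{Main results}

Set
\[
V(\theta)=-\log|1+e^{\ii\theta}|,\qquad g(\theta)=-\log|(e^{\ii\theta};t)_\infty|=\sum_{n\ge1}\frac{\cos n\theta}{n(1-t^n)} .
\]
Let $\mu$ be the positive measure of mass $c$ on the unit circle that minimizes
\begin{equation}\label{energy}
\iint g(\theta-\theta')\,d\mu\,d\mu+2\int V(\theta)\,d\mu .
\end{equation}
It is unique because $g$ has positive Fourier coefficients. In particular, it is invariant under complex conjugation. Let $S$ be its support, and put
\[
y(W)=\int\frac{W}{z-W}\,d\mu(z),\qquad Y(W)=\sum_{l\ge0}y(t^lW),\qquad \tau_*=Y'(0).
\]
On $S$ we use boundary values from inside the disc. For $\tau\in(0,1]$ define
\begin{equation}\label{Ddef}
\begin{aligned}
D_1(W)&=\frac{\tau}{1+W}+Y(W), & h_1(\tau)&=\min_{0\le W\le1}D_1(W),\\
D_2(W)&=c+D_1(W)-D_1(tW), & h_2(\tau)&=\min_{-1<W\le0}D_2(W).
\end{aligned}
\end{equation}

\begin{lemma}\label{critical}
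We have $0<\tau_*<1$. Let $J_1=(\tau_*,1)$ and $J_2=(0,\tau_*)$. For $\tau\in J_i$ the function $D_i$ has a single critical point $W_i$ in $(-1,1)$. It satisfies $D_i''(W_i)>0$, with $W_1>0$ and $W_2<0$. The function $h_i$ is continuous on $(0,1]$ and strictly concave on $J_i$. Moreover, $h_1(\tau)=\tau$ exactly when $\tau\le\tau_*$, and $h_2(\tau)=c$ exactly when $\tau\ge\tau_*$. Finally, $h_2\ge c/2$.
\end{lemma}

\begin{theorem}[Arctic curve]\label{LLN}
Let $t\in(0,1)$, $c>0$ and $m=\lfloor\tau N\rfloor$. As $N\to\infty$,
\[
\frac1N\bigl(\lambda_1'(m),\ \lambda_C'(m),\ \lambda_1(m),\ \lambda_m(m)\bigr)\longrightarrow\bigl(h_1(\tau),\ \tau-h_1(\tau),\ h_2(\tau),\ c-h_2(\tau)\bigr)
\]
in $\PP$-probability, uniformly for $\tau$ in compact subsets of $(0,1]$.
\end{theorem}

Draw the rescaled hexagon as $\{(\tau,v):0\le\tau\le2,\ 2|v|\le c+\min(\tau,2-\tau)\}$. The theorem says that the left half of the arctic curve is
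\begin{equation}\label{curve}
|v|=h_1(\tau)+h_2(\tau)-\frac{\tau+c}{2},\qquad 0<\tau\le1 .
\end{equation}
It touches the slanted sides at $\tau=\tau_*$. For $\tau\in J_i$ we put
\[
\sigma_i(\tau)=\bigl(\tfrac12W_i^2D_i''(W_i)\bigr)^{1/3}.
\]

\begin{theorem}[Fluctuations]\label{TW}
Let $X_1=\lambda_1'(m)$ and $X_2=\lambda_1(m)$. If $i\in\{1,2\}$ and $m/N\to\tau\in J_i$, then for all $x\in\mathbb R$
\[
\lim_{N\to\infty}\PP\left(\frac{X_i-Nh_i(m/N)}{\sigma_i(\tau)N^{1/3}}\le x\right)=F_{GUE}(x).
\]
The same holds with $X_1=m-\lambda'_C(m)$ and $X_2=C-\lambda_m(m)$.
\end{theorem}

Combined with a theorem of Aggarwal, Corwin and Hegde \cite{ACH}, this gives the analogue for the box of the Airy line ensemble conjecture in \cite{Dim}.

\begin{corollary}\label{Airy}
Let $\tau\in J_1$, $p=h_1'(\tau)$, $\sigma=\sigma_1(\tau)$ and $\beta=2\sigma^2/(p(1-p))$. Interpolate the paths $\lambda'_k$ linearly. The line ensemble
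\[
\frac{\lambda_k'(\tau N+\beta xN^{2/3})-Nh_1(\tau)-p\beta xN^{2/3}}{\sigma N^{1/3}},\qquad k\ge1,\ x\in\mathbb R,
\]
converges in law, uniformly on compact sets, to $\mathcal A_k(x)-x^2$, where $\mathcal A$ is the Airy line ensemble.
\end{corollary}

\subsection{Discussion and extensions}

At $t=0$ the variational problem is elementary. With $P=(1-W)/(1+W)$ one finds $2Y=\sqrt{P^2+c(c+2)}-P-c$, and \eqref{curve} becomes the inscribed ellipse $4v^2=c(c+2)\tau(2-\tau)$. We show in Section \ref{analytic} that $\tau_*\to1$ as $t\to1$. So the independence of $t$ found in \cite{Dim} is lost in the box.

The main idea of the proof is the following. The $C$ paths $\lambda_k'$ form a bridge, whose transfer matrix is diagonalized by Whittaker polynomials in $z_1,\dots,z_C$. The bridge is therefore an average of Hall-Littlewood processes with parameters $z_j$ on the unit circle. These processes are complex measures, and their expectations have no useful pointwise bound. However, the mirror symmetry of the box makes the averaging measure positive, and bounds the expectations in $L^2$ with respect to it. Atypical parameters can then be ignored. For typical ones we use Fredholm determinants.

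The argument requires a square base. It does not cover the fluctuations at the six tangency points or on the central slice $\tau=1$, and it does not give the limit shape inside the arctic curve. We also do not treat the volume-weighted measure, for which the conjectures of \cite{Dim} were stated.

\subsection{Outline}

Section \ref{general} collects the algebraic facts that we need. Section \ref{finite} contains the averaging identity and two Fredholm determinant formulas. In Section \ref{asymptotics} we prove the main results, assuming Lemma \ref{critical} and two analytic propositions. These three statements are proved in Section \ref{Ysec}.

\section{General definitions}\label{general}

\subsection{Symmetric functions}

We follow \cite{Mac}. The Macdonald functions are $P_\lambda(\,\cdot\,;q,t)$ and $Q_\lambda(\,\cdot\,;q,t)$, and $P_\lambda$ without parameters is the Hall-Littlewood case $q=0$. Thus $P_{\nu/\lambda}(1^k)$ is the sum of $\prod\psi$ over interlacing chains of length $k$ from $\lambda$ to $\nu$.

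For $z=(z_1,\dots,z_C)$ let $F_\lambda(z)=P_{\lambda'}(z;t,0)$. It vanishes unless $\lambda_1\le C$. The Pieri rule \cite[VI (6.24)]{Mac} gives
\begin{equation}\label{pieri}
F_\lambda(z)\prod_{j=1}^C(1+z_j)^k=\sum_\nu P_{\nu/\lambda}(1^k)F_\nu(z).
\end{equation}
By \cite[VI.9]{Mac}, the $F_\lambda$ with $\lambda_1\le C$ are orthogonal on the torus $|z_j|=1$ for the nonnegative weight $\prod_{j\ne k}(z_j/z_k;t)_\infty$, and
\begin{equation}\label{norm}
\|F_\lambda\|^2=\mathrm{const}\cdot\prod_{k=1}^{C-1}(t;t)_{d_k(\lambda)} .
\end{equation}
We also use the duality \cite[VI (5.1)]{Mac}: the automorphism $p_k\mapsto(-1)^{k-1}\frac{1-q^k}{1-t^k}p_k$ sends $P_\lambda(\,\cdot\,;q,t)$ to $Q_{\lambda'}(\,\cdot\,;t,q)$, and $Q_\lambda(\,\cdot\,;q,t)$ to $P_{\lambda'}(\,\cdot\,;t,q)$.

\subsection{Macdonald and Schur measures}

For specializations $\rho,\rho'$ and a function $O$ on partitions, let
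\[
\langle O\rangle_{q,t}=\frac{\sum_\lambda O(\lambda)P_\lambda(\rho;q,t)Q_\lambda(\rho';q,t)}{\sum_\lambda P_\lambda(\rho;q,t)Q_\lambda(\rho';q,t)} .
\]
This is a formal power series in the $p_k(\rho)$ and $p_k(\rho')$, so no positivity is required. By \cite[Proposition 3.3 and Remark 3.4]{Bor},
\begin{equation}\label{indep}
\Bigl\langle\prod_{i\ge1}\frac{1+\zeta q^{\lambda_i}t^{-i}}{1+\zeta t^{-i}}\Bigr\rangle_{q,t}\quad\text{does not depend on }q .
\end{equation}
This is stated there for arbitrary finite sets of small positive variables, which implies the identity of formal series.

The case $q=t$ is the Schur measure. Let $H_\rho(v)=\exp\sum_kp_k(\rho)v^k/k$. By \cite{Oko}, the points $\lambda_i-i$ then have determinantal correlations with kernel
\begin{equation}\label{schur}
\frac1{(2\pi\ii)^2}\oint\!\!\oint_{|W|<|Z|}\frac{H_\rho(Z)H_{\rho'}(1/W)}{H_\rho(W)H_{\rho'}(1/Z)}\,\frac{W^{b}}{Z^{a+1}}\,\frac{dZ\,dW}{Z-W},\qquad a,b\in\mathbb Z .
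\end{equation}

\subsection{Fredholm determinants}

Given functions $G,\Theta$ and contours $\Gamma_Z,\Gamma_W$, put
\begin{equation}\label{fred}
\mathcal D[G,\Theta]=1+\sum_{k\ge1}\frac{(-1)^k}{k!}\int_{\Gamma_Z^k}\int_{\Gamma_W^k}\det\Bigl[\frac1{Z_a-W_b}\Bigr]_{a,b=1}^k\prod_{a=1}^k\Theta\Bigl(\frac{Z_a}{W_a}\Bigr)\frac{G(Z_a)}{G(W_a)}\frac{dZ_a\,dW_a}{(2\pi\ii)^2Z_a}.
\end{equation}
The series converges by Hadamard's inequality when its ingredients are bounded on the contours. The distribution function $F_{GUE}(x)$ is the Fredholm determinant $\det(I-K_{Ai})$ on $L^2(x,\infty)$, where
\begin{equation}\label{airy}
K_{Ai}(a,b)=\frac1{(2\pi\ii)^2}\iint\frac{e^{z^3/3-az}}{e^{w^3/3-bw}}\,\frac{dz\,dw}{z-w}.
\end{equation}
Both contours are oriented upward, and the $z$-contour lies to the right. They go to infinity at angles $\pm\alpha_Z$ and $\pm\alpha_W$, where
\begin{equation}\label{angles}
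\pi/6<\alpha_Z<\pi/2<\alpha_W<5\pi/6 .
\end{equation}

\section{Finite size formulas}\label{finite}

\subsection{The box as an average of Hall-Littlewood measures}

Let $\tilde\PP$ be the probability measure obtained by omitting the factor with $k=C$ from the first product in \eqref{weight}. Thus
\begin{equation}\label{RN}
d\PP/d\tilde\PP\ \propto\ (t;t)_{\lambda'_C(N)} .
\end{equation}
For $m\le N$ the gap $d_C=\lambda'_C$ never decreases, so the new weight involves only $d_1,\dots,d_{C-1}$. Taking the complement of $\pi$ in the box exchanges $d_k$ and $d_{C-k}$. Hence $\tilde\PP$ is invariant under
\begin{equation}\label{complement}
\lambda_i(m)\mapsto C-\lambda_{m+1-i}(m),\qquad\text{equivalently}\qquad\lambda'_k(m)\mapsto m-\lambda'_{C+1-k}(m),
\end{equation}
applied together with the mirror map on the right half.

Let $\QQ$ be the probability measure on the torus $z_j=e^{\ii\theta_j}$, $1\le j\le C$, with density proportional to
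\[
\prod_j|1+z_j|^{2N}\prod_{j\ne k}(z_j/z_k;t)_\infty=\exp\Bigl(-2N\sum_jV(\theta_j)-\sum_{j\neq k}g(\theta_j-\theta_k)\Bigr).
\]
For $m\le N$ and a function $O$ on partitions, define
\begin{equation}\label{symbol}
\hat O(z)=\prod_j(1+z_j)^{-m}\sum_\lambda O(\lambda)P_\lambda(1^m)F_\lambda(z).
\end{equation}
By duality, this is the expectation of $O$ under a Hall-Littlewood measure with complex parameters.

\begin{proposition}\label{mixture}
For every $m\le N$ and every $O$,
\[
\tilde\EE\bigl[O(\lambda(m))\bigr]=\int\hat O\,d\QQ,\qquad\int|\hat O|^2\,d\QQ\le\sup|O|^2 .
\]
\end{proposition}

\begin{proof}
Let $\Phi=\prod_j(1+z_j)^N=\sum_\nu P_\nu(1^N)F_\nu$. By \eqref{weight} and \eqref{norm},
\[
\tilde\PP(\lambda(N)=\nu)=P_\nu(1^N)^2\|F_\nu\|^2/\|\Phi\|^2 .
\]
Given $\lambda(N)=\nu$, the slice $\lambda(m)$ equals $\lambda$ with probability $P_\lambda(1^m)P_{\nu/\lambda}(1^{N-m})/P_\nu(1^N)$. Let $e(\nu)$ be the conditional expectation of $O(\lambda(m))$. Then \eqref{pieri} gives
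\[
\hat O\,\Phi=\sum_\nu e(\nu)P_\nu(1^N)F_\nu .
\]
By orthogonality,
\[
\int\hat O\,d\QQ=\frac{\langle\hat O\Phi,\Phi\rangle}{\|\Phi\|^2}=\tilde\EE\,e(\lambda(N)),\qquad\int|\hat O|^2d\QQ=\frac{\|\hat O\Phi\|^2}{\|\Phi\|^2}=\tilde\EE\,|e(\lambda(N))|^2 .
\]
Since $|e|\le\sup|O|$, both claims follow.
\end{proof}

\subsection{Fredholm determinant formulas}

Fix an integer $n\ge0$ and put $\epsilon=-\log t$. We use the observables
\[
O_1(\lambda)=\frac1{(-t^{n+1-\lambda_1'};t)_\infty},\qquad O_2(\lambda)=t^{\sum_i\max(\lambda_i-n,0)} .
\]
The first is the one used in \cite{Dim}. The second detects the largest part. Set
\begin{align*}
G_1(Z)&=Z^{-n}(1+1/Z)^{-m}\prod_j\frac1{(z_jZ;t)_\infty}, &\Theta_1(v)&=\sum_{a\in\mathbb Z}\frac{v^{-a}}{1+t^a},\\
G_2(Z)&=Z^{-n}\Bigl(\frac{1+tZ}{1+Z}\Bigr)^m\prod_j\frac1{1-z_j/Z}, &\Theta_2(v)&=\frac v{v-1}.
\end{align*}
The series $\Theta_1$ converges for $1<|v|<1/t$. Expanding $(1+t^a)^{-1}$ in powers of $t^{|a|}$ continues it meromorphically to $\mathbb C\setminus\{0\}$, with poles only in $t^{\mathbb Z}$. Both functions satisfy $\Theta_i(v)\sim1/(v-1)$ as $v\to1$.

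\begin{proposition}\label{formulas}
Let $|z_j|=1$ and $z_j\ne-1$. Then $\hat O_i(z)=\mathcal D[G_i,\Theta_i]$ for the following contours.
\begin{enumerate}
\item For $i=1$, they are positively oriented curves $e^{\gamma_Z(\theta)+\ii\theta}$ and $e^{\gamma_W(\theta)+\ii\theta}$ with $0<\gamma_Z-\gamma_W<\epsilon$. The curve $\Gamma_Z$ encloses $-1$ and none of the points $1/z_j$.
\item For $i=2$, $\Gamma_W$ is a positively oriented loop around $0$ in the unit disc. The loop $\Gamma_Z$ separates $-1$ from $\Gamma_W$ and the $z_j$, and has $-1$ on its right.
\end{enumerate}
\end{proposition}

\begin{proof}
In \eqref{symbol}, replace $1^m$ by $(x,\dots,x)$ and $1+z_j$ by $1+xz_j$. We first take $x>0$ small, so that all the series below converge absolutely.

(1) By duality, $F_\lambda(z)=Q_\lambda(\rho_z;0,t)$, where $p_k(\rho_z)=(-1)^{k-1}p_k(z)/(1-t^k)$. Compare $q=0$ with $q=t$ in \eqref{indep}, taking $\zeta=t^{n+1}$, and divide by $(-\zeta;t)_\infty$. The complement of $\{\lambda_i-i\}$ in $\mathbb Z$ is $\{j-1-\lambda'_j\}$, so
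\[
\hat O_1=\Bigl\langle\prod_{j\ge1}\Bigl(1-\frac1{1+t^{\lambda_j'-j-n}}\Bigr)\Bigr\rangle_{t,t}.
\]
On the right, $\lambda'$ follows the Schur measure with $H_\rho(v)=\prod_j(z_jv;t)_\infty^{-1}$ and $H_{\rho'}(v)=(1+xv)^m$. Expand the product and use \eqref{schur} on circles with $x<|W|<|Z|<\min(1,|W|/t)$. Each sum over a position $a\in\mathbb Z$ contributes $(W/Z)^n\Theta_1(Z/W)$. We obtain \eqref{fred}, with $1+x/Z$ in place of $1+1/Z$ in $G_1$.

Deform the circles into $\Gamma_Z$ and $\Gamma_W$ by interpolating the logarithms of the radii linearly. Throughout the deformation $Z/W\notin t^{\mathbb Z}$, so no pole is crossed. Both sides are now analytic in $x$ near $[0,1]$, and we may set $x=1$.

(2) Use \eqref{indep} to compare the parameter pairs $(t,b)$ and $(0,b)$. Take $\zeta=b^{n+1/2}$ and let $b\to0$ in each coefficient of the series. The factors with $i\le n$ tend to $1$. Calling the partition $\kappa$, we get
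\[
\bigl\langle t^{\kappa_{n+1}+\kappa_{n+2}+\cdots}\bigr\rangle_{t,0}=\bigl\langle\mathbf 1\{\kappa_{n+1}=0\}\bigr\rangle_{0,0}.
\]
Take the specializations $z$ and $p_k\mapsto(-1)^{k-1}(1-t^k)mx^k$, and put $\lambda=\kappa'$. By duality the left side is $\hat O_2$. The right side is the weight of $\{\lambda_1\le n\}$ under the Schur measure with
\[
H_\rho(v)=\Bigl(\frac{1+txv}{1+xv}\Bigr)^m,\qquad H_{\rho'}(v)=\prod_j(1-z_jv).
\]
Here we replaced $v$ by $-v$ in both specializations, which does not change the measure.

Apply inclusion-exclusion over the positions $a\ge n$, using \eqref{schur} with $|W|<1<|Z|<1/x$. This gives \eqref{fred}. The integrand is $O(Z^{-2})$ at infinity, so $\Gamma_Z$ can be deformed on the Riemann sphere into a negatively oriented loop around $-1/x$. We then continue analytically to $x=1$, moving the loop with the pole, and deform it to the stated contour.
\end{proof}

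\section{GUE asymptotics}\label{asymptotics}

\subsection{Two analytic statements}

The first statement describes typical parameters.

\begin{proposition}\label{gas}
The support is an arc $S=\{e^{\ii\theta}:|\theta|\le\varphi\}$ with $0<\varphi<\pi$. Under $\QQ$, $\max_j\operatorname{dist}(z_j,S)\to0$ in probability. For every compact $\mathsf K\subset\mathbb C\setminus S$, the random variables
\[
\sup_{W\in\mathsf K}\Bigl|\sum_j\frac W{z_j-W}-Ny(W)\Bigr|
\]
are bounded in probability as $N\to\infty$.
\end{proposition}

The second provides the contours. For $\tau\in J_i$, let
\[
u_i(W)=\Re\int_{W_i}^W\bigl(D_i(v)-h_i(\tau)\bigr)\frac{dv}v .
\]
This is single-valued, since it is a combination of logarithmic potentials of real measures. In the coordinate $w=\log(W/W_i)$ we have
\begin{equation}\label{cubic}
D_i-h_i=\sigma_i^3w^2+O(w^3),\qquad u_i=\tfrac13\sigma_i^3\Re w^3+O(|w|^4).
\end{equation}

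\begin{proposition}\label{contours}
Let $\tau\in J_i$. There are piecewise smooth loops $\Gamma_Z,\Gamma_W$ with the following properties.
\begin{enumerate}
\item They avoid the singularities of $D_i$ and meet only at $W_i$. In the coordinate $w$ they leave this point at angles satisfying \eqref{angles}.
\item Away from $W_i$, we have $u_i<0$ on $\Gamma_Z$ and $u_i>0$ on $\Gamma_W$.
\item Except for touching at $W_i$, they satisfy the conditions of Proposition \ref{formulas} whenever all $z_j$ are close enough to $S$.
\end{enumerate}
\end{proposition}

\subsection{Convergence of the Fredholm determinants}

\begin{proposition}\label{limit}
Let $m/N\to\tau\in J_i$ and $n=\lfloor Nh_i(m/N)+x\sigma_i(\tau)N^{1/3}\rfloor$. Then $\hat O_i\to F_{GUE}(x)$ in $\QQ$-probability.
\end{proposition}

\begin{proof}
In this proof $D_i$, $h_i$, $W_i$ and $u_i$ are taken at the value $m/N$. Take the contours for $\tau$ and dilate them so that they pass through the new $W_i$. Let $\ell$ denote arc length from $W_i$. By \eqref{cubic} and compactness, there is $\delta>0$ such that, for large $N$, $u_i\le-\delta\ell^3$ on $\Gamma_Z$ and $u_i\ge\delta\ell^3$ on $\Gamma_W$. Move the part of $\Gamma_Z$ within distance $O(N^{-1/3})$ of $W_i$ outward by $O(N^{-1/3})$, so that the two contours are at least a constant times $N^{-1/3}$ apart. Proposition \ref{formulas} now applies with probability tending to one.

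Differentiation gives
\begin{align*}
\frac{ZG_1'}{G_1}&=-n+\frac m{1+Z}+\sum_{l\ge0}\sum_j\frac{t^lZ}{\bar z_j-t^lZ},\\
\frac{ZG_2'}{G_2}&=-n+C+\frac m{1+Z}-\frac m{1+tZ}+\sum_j\frac Z{z_j-Z}.
\end{align*}
The measure $\QQ$ is invariant under conjugation. The error in Proposition \ref{gas} is analytic near $0$ and vanishes there, so it is summable over $l$. Therefore
\begin{equation}\label{logder}
\frac{ZG_i'(Z)}{G_i(Z)}=N\bigl(D_i(Z)-h_i\bigr)-x\sigma_iN^{1/3}+O(N^{1/6})
\end{equation}
uniformly near the contours, on an event whose probability tends to one. We work on this event.

Integrating \eqref{logder} along the contours yields, with a constant $K$,
\[
\Bigl|\frac{G_i(Z)}{G_i(W_i)}\Bigr|,\ \Bigl|\frac{G_i(W_i)}{G_i(W)}\Bigr|\ \le\ K\exp\bigl(-\delta N\ell^3+KN^{1/3}\ell\bigr)
\]
for $Z\in\Gamma_Z$ and $W\in\Gamma_W$. Both $|\Theta_i(Z/W)|$ and $|Z-W|^{-1}$ are at most $KN^{1/3}$. Substitute
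\[
\log(Z/W_i)=z/(\sigma_iN^{1/3}),\qquad\log(W/W_i)=w/(\sigma_iN^{1/3}).
\]
The integrands then have an integrable majorant, and Hadamard's inequality bounds the $k$-th term of \eqref{fred} by $K_1^kk^{k/2}/k!$ for a constant $K_1$. By \eqref{cubic}, \eqref{logder} and dominated convergence, this term tends to
\[
\frac{(-1)^k}{k!}\int\!\cdots\!\int\det\Bigl[\frac1{z_a-w_b}\Bigr]\prod_{a=1}^k\frac{e^{z_a^3/3-xz_a}}{e^{w_a^3/3-xw_a}}\frac{dz_a\,dw_a}{(2\pi\ii)^2(z_a-w_a)} .
\]
Write $e^{-x(z-w)}/(z-w)=\int_x^\infty e^{-r(z-w)}dr$ and compare with \eqref{airy}. The limit is the $k$-th term of the series for $F_{GUE}(x)$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems \ref{LLN} and \ref{TW}]
We first work under $\tilde\PP$. Since $0\le O_i\le1$, Proposition \ref{mixture} shows that $\hat O_i$ is bounded in $L^2(\QQ)$, and hence uniformly integrable. Proposition \ref{limit} gives
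\[
\tilde\EE\bigl[O_i(\lambda(m))\bigr]=\int\hat O_i\,d\QQ\longrightarrow F_{GUE}(x)\qquad\text{for every }x .
\]
Uniformly in $\lambda$, we have $O_i\to1$ as $X_i-n\to-\infty$ and $O_i\to0$ as $X_i-n\to+\infty$. Since $F_{GUE}$ is continuous, the first statement of Theorem \ref{TW} holds for $\tilde\PP$. The second follows from \eqref{complement}.

In particular, $X_i/N\to h_i(\tau)$ for $\tau\in J_i$. For $m\le N$ the sequence $\lambda_1'(m)$ starts at $0$ and has increments in $\{0,1\}$, while $\lambda_1(m)$ is nondecreasing and at most $C$. By Lemma \ref{critical} the convergence therefore extends to all $\tau\in(0,1]$. Monotonicity makes it locally uniform. With \eqref{complement}, this proves Theorem \ref{LLN} for $\tilde\PP$.

Finally, $\lambda_C'(N)/N\to1-h_1(1)>0$. So the right side of \eqref{RN}, which lies in $[(t;t)_\infty,1]$, converges to $(t;t)_\infty$ in $\tilde\PP$-probability. The total variation distance between $\PP$ and $\tilde\PP$ thus tends to zero, and both theorems hold for $\PP$.
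\end{proof}

\begin{proof}[Proof of Corollary \ref{Airy}]
We use the following consequence of \cite[Theorem 3.20]{ACH}, which rests on the characterization in \cite{AH}. Take ensembles of ordered Bernoulli paths on intervals extending a distance of order $N$ on both sides of the origin. Suppose they have the Hall-Littlewood Gibbs property for a fixed $t$: each decrease of a gap from $d$ to $d-1$ has weight $1-t^d$. Center them, remove a slope $p\in(0,1)$, and scale time by $\beta N^{2/3}$ and height by $\sigma N^{1/3}$, where $p(1-p)\beta=2\sigma^2$. Suppose that at each time $x$ the top curve converges in law to a GUE Tracy-Widom variable minus $x^2$. Then the ensembles converge to $\mathcal A_k(x)-x^2$.

By \eqref{weight}, the paths $\lambda'_k$, $k\ge1$, have this Gibbs property on $[0,N]$. Differentiating \eqref{Ddef} and the equation $D_1'(W_1)=0$ in $\tau$ gives
\[
p=\frac1{1+W_1},\qquad h_1''(\tau)=-\frac1{(1+W_1)^4D_1''(W_1)}=-\frac{p^2(1-p)^2}{2\sigma^3}.
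\]
Hence $h_1''(\tau)\beta^2/2=-\sigma$. The required one-point convergence is Theorem \ref{TW} at $m=\lfloor\tau N+\beta xN^{2/3}\rfloor$.
\end{proof}

\section{The function $Y$}\label{Ysec}

We prove Proposition \ref{gas}, Lemma \ref{critical} and Proposition \ref{contours}, in this order. No closed formula for $\mu$ is needed.

\subsection{The log-gas}

We have $V''\ge1/4$ on $(-\pi,\pi)$. The function $g$ is strictly convex on $(0,2\pi)$. Indeed, $e^{-2g}$ is $2\sin(\theta/2)$ times the theta function $|(e^{\ii\theta};t)_\infty(te^{-\ii\theta};t)_\infty|$. By Jacobi's imaginary transformation, the latter is a constant multiple of
\[
e^{-\theta^2/2\epsilon}\sinh(\pi\theta/\epsilon)\prod_{l\ge1}\bigl(1-e^{-2\pi(2\pi l-\theta)/\epsilon}\bigr)\bigl(1-e^{-2\pi(2\pi l+\theta)/\epsilon}\bigr),
\]
and every factor is log-concave on $(0,2\pi)$.

\begin{proof}[Proof of Proposition \ref{gas}]
\textbf{Step 1: the minimizer.} The potential $U=V+g*\mu$ equals a constant $U_0$ on $S$, and is at least $U_0$ elsewhere. As $V\to\infty$ at $\pm\pi$, the support avoids $-1$. Since $g(\theta)+\log|\theta|$ is analytic on $(-2\pi,2\pi)$, $\mu$ is also an ordinary logarithmic equilibrium measure on the line, in an analytic external field. By \cite{DKM} its density is bounded, so $g*\mu$ is continuous.

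Off the support $U''\ge1/4$. There is therefore no gap between two points of the support, and $S$ is an arc $|\theta|\le\varphi<\pi$. Moreover $U'>0$ on $(\varphi,\pi)$.

In this one-interval situation the density is $M(\theta)\sqrt{\varphi^2-\theta^2}$ with $M$ analytic, and $U'=\pi M\sqrt{\theta^2-\varphi^2}$ just to the right of $\varphi$. The bound $U''\ge1/4$ forces $M(\pm\varphi)>0$. At an interior zero of $M$ the density would vanish to second order, and differentiation under the integral would give $U''=V''+g''*\mu>0$ there. This is impossible, so $M>0$ on $[-\varphi,\varphi]$.

\textbf{Step 2: outliers.} Let $I\subset(-\pi,\pi)$ be a small closed neighborhood of $[-\varphi,\varphi]$. By the standard large deviation bound for log-gases, $N^{-1}\sum\delta_{\theta_j}$ lies in any given weak neighborhood of $\mu$, except on an event of probability $e^{-\delta'N^2}$ with $\delta'>0$.

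Given the other points, $\theta_1$ has density proportional to $e^{-2NU_N}$, where $U_N=V+N^{-1}\sum_{j\ge2}g(\cdot-\theta_j)$. If the neighborhood is small, lower semicontinuity gives $U_N\ge U_0+2\delta$ outside $I$ for some $\delta>0$. Continuity of $g*\mu$ gives $c^{-1}\int U_N\,d\mu\le U_0+\delta$. By Jensen's inequality the normalizing integral is then at least a constant times $e^{-2N(U_0+\delta)}$. So $\QQ(\theta_1\notin I)$ is exponentially small, and we may condition all points to lie in $I$.

\textbf{Step 3: linear statistics.} We use the one-cut central limit theorem of \cite[Section 8]{BGK}. It concerns densities on $I^C$ proportional to $\prod_{j<k}|\theta_j-\theta_k|^2\exp\frac12\sum_{j,k}T(\theta_j,\theta_k)$, with $T$ holomorphic near $I^2$. Suppose that the energy is strictly convex and that the minimizer has a one-interval density as in Step 1, with $M>0$. Then analytic linear statistics, centered by the minimizer, converge in law to Gaussians without normalization. Our conditioned measure has this form, with
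\[
T(\theta,\theta')=-2g(\theta-\theta')-2\log|\theta-\theta'|-\tfrac{2N}C\bigl(V(\theta)+V(\theta')\bigr).
\]
The theorem applies once $N/C$ is replaced by $1/c$.

On the convex set of ordered configurations, the negative logarithm of the density has Hessian at least a constant times $N$. Hence $\sum_jf(\theta_j)$ has sub-Gaussian tails about its mean, with variance parameter $O(\sup_I|f'|^2)$. By the central limit theorem its mean is then $N\int f\,d\mu+O(1)$. By the uniform boundedness principle, this holds uniformly for holomorphic $f$ bounded by one on a fixed neighborhood of $I$.

Restoring $N/C$ multiplies the density by $\exp(-2(N-C/c)\sum_jV(\theta_j))$. After normalization this factor is bounded in $L^2$, by the same tail bound. So the expectation of $|\sum_jf(\theta_j)-N\int f\,d\mu|$ is uniformly bounded. Apply this to $f(\theta)=W/(e^{\ii\theta}-W)$, with $W$ on a contour surrounding $\mathsf K$, and use Cauchy's formula.
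\end{proof}

\subsection{Analytic properties}\label{analytic}

Let $\DD_+$ be the open upper half of the unit disc, and put $\xi(W)=W/(1+W)$. The map $\xi$ sends $\DD_+$ onto $\{\Re\xi<1/2,\ \Im\xi>0\}$, and $\xi(e^{\ii\theta})=\frac12+\frac{\ii}2\tan\frac\theta2$.

By Step 1 above, $Y$ is continuous on the closed disc. It is analytic up to the boundary except at $e^{\pm\ii\varphi}$, where $Y'$ has an inverse square root singularity. On the circle, $\Im Y=-(g*\mu)'$ and $\Im\xi=V'$. The equilibrium condition and the convexity of $g$ give
\begin{equation}\label{jfun}
\frac{\Im Y(e^{\ii\theta})}{\Im\xi(e^{\ii\theta})}\quad\text{equals $1$ on $(0,\varphi]$ and decreases strictly to $0$ on $[\varphi,\pi)$.}
\end{equation}
By the maximum principle,
\begin{equation}\label{ImY}
\Im Y<\Im\xi\quad\text{in }\DD_+ .
\end{equation}
Note also that $\Re y+c/2$ is positive inside the disc, negative outside it, and zero on the circle away from $S$.

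\begin{lemma}\label{typical}
The function $\Re Y(e^{\ii\theta})$ is strictly decreasing on $[0,\pi]$. There is a nonzero positive measure $\kappa$ on $(-2,2]$ such that
\begin{equation}\label{robertson}
Y'(W)=\int\frac{d\kappa(a)}{1-aW+W^2},\qquad|W|<1 .
\end{equation}
\end{lemma}

\begin{proof}
The function $H=\Im(WY'(W))=-\partial_\theta\Re Y$ is harmonic in $\DD_+$ and vanishes on $(-1,1)$. For $W=e^{\ii\theta}$ with $0<\theta<\varphi$, the number $W\xi'(W)$ is real, so $H$ is the outward normal derivative of $\Im(Y-\xi)$. This is positive by \eqref{jfun}, \eqref{ImY} and Hopf's lemma. For $\varphi<\theta\le\pi$, the real part of $Y(W)-Y(tW)=y(W)$ is constant, and therefore
\[
H(W)=H(tW).
\]
The singularity at $e^{\ii\varphi}$ is too weak to affect the minimum principle. A negative infimum of $H$ would thus be approached on the arc $\varphi<\theta\le\pi$. By the last display it would be attained inside $\DD_+$, which is impossible. So $H>0$ in $\DD_+$, and then also on that arc for $\theta<\pi$. This proves the first claim.

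We have shown that $WY'$ is typically real. Robertson's representation \cite[Section 2.8]{Dur} gives \eqref{robertson} with a measure on $[-2,2]$. There is no atom at $-2$, because $Y$ is analytic at $-1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{critical}]
Let $k_a(W)=(1+W)^2/(1-aW+W^2)$. For $a>-2$ it is positive on $(-1,1)$ and has positive derivative there. Also $k_a(-1)=0$ and $k_a(0)=1$. A direct computation from \eqref{robertson} gives
\begin{align*}
D_1'&=\frac{T_1-\tau}{(1+W)^2}, & T_1(W)&=\int k_a(W)\,d\kappa(a),\\
D_2'&=\frac{(1-t)(1-tW^2)}{(1+W)^2(1+tW)^2}\,(T_2-\tau), & T_2(W)&=\int k_a(W)k_a(tW)\,d\kappa(a).
\end{align*}
Both $T_i$ have positive derivative, tend to $0$ at $-1$, and equal $\tau_*$ at $0$. By \eqref{jfun}, $Y'(1)=\xi'(1)=1/4$, so $T_1(1)=1$.

This proves $0<\tau_*<1$, the claims about $W_i=T_i^{-1}(\tau)$, and the criteria for $h_1=\tau$ and $h_2=c$. Continuity follows from the continuous dependence of the minimizer on $\tau$. On $J_i$, the derivative $h_i'=(\partial_\tau D_i)(W_i)$ is strictly decreasing, since $\partial_\tau D_i'<0$ and $W_i$ increases with $\tau$. Finally, $D_2\ge c+y>c/2$ on $(-1,0]$.
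\end{proof}

We can now justify the limit mentioned in the introduction. By \eqref{robertson}, the Taylor coefficients $(1-t^n)^{-1}\int z^n d\mu$ of $Y$ are bounded in modulus by $\tau_*<1$. As $t\to1$ the measure $\mu$ therefore tends to the uniform measure, and $\varphi\to\pi$. By \eqref{jfun},
\[
\tau_*=\frac2\pi\int_0^\pi\Im Y(e^{\ii\theta})\sin\theta\,d\theta\ \ge\ \frac{\varphi-\sin\varphi}\pi\longrightarrow1 .
\]

\subsection{Descent contours for the floor and the ceiling}

We prove Proposition \ref{contours} for $i=1$, and drop the index from $D_1$, $h_1$ and $u_1$. With $W=e^{s+\ii\theta}$ we have
\begin{equation}\label{partials}
\partial_su=\Re D-h,\qquad\partial_\theta u=-\Im D .
\end{equation}
Because of the poles of $\Theta_1$, the two contours must stay close to each other. In \cite{Dim} they lie on either side of a circle on which the real part of the exponent is constant. The next lemma gives a replacement for that circle.

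\begin{lemma}\label{level}
There is a smooth, even, $2\pi$-periodic function $\gamma$ with $e^{\gamma(0)}=W_1$, such that $u=0$ on the curve $s=\gamma(\theta)$ and $\partial_su<0$ on it for $0<|\theta|\le\pi$. The curve encloses $-1$, and all the arcs $t^{-l}S$, $l\ge0$, lie outside it.
\end{lemma}

Given the lemma, take $\gamma_Z=\gamma+\eta|\theta|$ and $\gamma_W=\gamma-\eta|\theta|$ for $|\theta|\le\pi$, with a small $\eta>0$. The required signs of $u$ follow from \eqref{cubic} for small $|\theta|$, and from compactness elsewhere. The other conditions of Proposition \ref{contours} are immediate.

\begin{proof}[Proof of Lemma \ref{level}]
We trap the level curve between two arcs on which $u$ has opposite signs, and then continue it outside the disc.

\textbf{Step 1: $D$ is a conformal map.} We have $dD/d\xi=T_1-\tau$. This has positive imaginary part in $\DD_+$, because $k_a=1+(a+2)/(W+W^{-1}-a)$. Since $\xi(\DD_+)$ is convex, $D$ is injective on $\DD_+$. Let $\Delta=D(\DD_+)$.

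Along $(-1,1]$ the function $D$ decreases from $+\infty$ to $h$, and then increases to $D(1)$. By Lemma \ref{typical}, the real part strictly decreases along the curve $\mathcal C=\{D(e^{\ii\theta}):0\le\theta<\pi\}$. By \eqref{jfun}, $\mathcal C$ first runs in the upper half-plane. It crosses the real axis once, at a point $x_1=D(e^{\ii\varphi_1})$ with $\varphi_1>\varphi$, and then its imaginary part tends to $-\infty$.

The domain $\Delta$ is a component of the complement of $\mathcal C\cup[h,\infty)$. It contains the points just below $(h,\infty)$ and those just above $(h,D(1))$. Therefore $x_1<h$, and
\[
\Delta=\Delta_+\cup(x_1,h)\cup\Delta_- .
\]
Here $\Delta_+$ is the bounded region between $\mathcal C$ and $[x_1,D(1)]$, and $\Delta_-$ is the part of the lower half-plane to the right of $\mathcal C$. Note that
\begin{equation}\label{inclusion}
\Delta_+\subset\{\Re x>x_1\},\qquad\{\Re x>x_1,\ \Im x<0\}\subset\Delta_- .
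\end{equation}
Define two arcs starting at $W_1$:
\[
L=D^{-1}\bigl((x_1,h)\bigr),\qquad R=D^{-1}\bigl(\{h-\ii v:v>0\}\bigr).
\]
They end at $e^{\ii\varphi_1}$ and $-1$, respectively.

\textbf{Step 2: $u<0$ on $L$.} Write $\xi=\frac12-a+\ii b$. The function $\Im Y$ is bounded and harmonic for $a>0$, and odd in $b$. Its boundary values are $b\,j(|b|)$, where $j$ is nonincreasing by \eqref{jfun}. For odd functions the Poisson formula can be written as
\[
\frac{\Im Y}b=\frac1{\pi^2}\int_{\mathbb R^3}\frac{a\,j(|\mathbf x'|)\,d\mathbf x'}{(a^2+|\mathbf x-\mathbf x'|^2)^2},\qquad|\mathbf x|=b,
\]
as one checks by integrating over spheres. A convolution of radially nonincreasing functions is radially nonincreasing, so $\Im Y/b$ is nonincreasing in $b>0$. On $L$ we have $\Im Y/b=\tau$, and hence $\Re T_1=\partial_b\Im Y\le\tau$.

Thus $\arg(dD/d\xi)\in[\pi/2,\pi)$ on $L$. As we move along $L$ away from $W_1$, $D$ decreases, so $\arg d\xi\in(0,\pi/2]$. In particular $\Re\xi\ge\xi(W_1)>0$ on $L$, which gives $\arg(\xi(1-\xi))\in(0,\pi/2)$. It follows that
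\[
ds=\Re\frac{d\xi}{\xi(1-\xi)}>0,\qquad du=(D-h)\,ds<0 .
\]

\textbf{Step 3: $u>0$ on $R$.} We use two reflections, as in the method of moving planes. The function $B(x)=-\log|D^{-1}(x)|$ is positive and harmonic in $\Delta$, and vanishes on $\mathcal C$. Put $B_\pm(x)=B(\Re x\pm\ii|\Im x|)$, with boundary values on the real axis.

By \eqref{inclusion}, $B_-$ is defined on $\{\Re x>x_1\}$. By Schwarz reflection it is harmonic off $[x_1,h]$, except for a positive logarithmic pole at $D(0)=\tau>h$. Similarly, $B_+$ is harmonic in the domain formed by $\Delta_+$, its mirror image and $(h,D(1))$. The boundary of this domain consists of $[x_1,h]$, where $B_+=B_-$, and of two arcs, where $B_+=0\le B_-$. The minimum principle gives
\begin{equation}\label{reflect}
B\le B_-\quad\text{on }\Delta_+ .
\end{equation}

Now consider $E(x)=B_-(2h-\bar x)-B(x)$ on the connected set $\Delta\cap\{\Re x<h\}$. It is superharmonic and bounded below. It is positive on the part of the boundary that lies on $\mathcal C$. On the line $\Re x=h$ it vanishes for $\Im x\le0$, and is nonnegative for $\Im x>0$ by \eqref{reflect}. So $E>0$, and Hopf's lemma gives $\partial B/\partial\Re x>0$ at every point $h-\ii v$ with $v>0$.

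By the Cauchy-Riemann equations, $\theta$ increases with $v$ along $R$. By \eqref{partials}, $du=v\,d\theta>0$ there.

\textbf{Step 4: the level curve in the disc.} Let $\Omega$ be the region bounded by $L$, $R$ and the arc $\varphi_1\le\theta\le\pi$. In $\Omega$ we have $\partial_su<0$ and $\partial_\theta u>0$. In the coordinate $w$, the arcs $L$ and $R$ leave $W_1$ at angles $\pi/2$ and $3\pi/4$. By Steps 2 and 3, the branch of $\{u=0\}$ that leaves $W_1$ at angle $\pi/2$ lies between them.

As long as this branch remains in $\Omega$, it is a graph $s=\gamma(\theta)$ with $\gamma'>0$. It cannot reach $L$ or $R$. It cannot reach $-1$ either, since $u=+\infty$ there. So it reaches the circle at a point $e^{\ii\theta_1}$ with $\varphi_1<\theta_1<\pi$, and $u(e^{\ii\theta})>0$ for $\theta_1<\theta<\pi$.

\textbf{Step 5: the level curve outside the disc.} We have $\Re(1+W)^{-1}\ge1/2$ on the closed disc, with strict inequality inside. Hence $\Re Y<h-\tau/2$ on the closure of $L$ and on the arc $\varphi_1\le\theta\le\pi$. The same holds on $[-1,W_1]$, since $Y$ is increasing there. By the maximum principle there is $\delta>0$ such that
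\begin{equation}\label{ReY}
\Re Y\le h-\tau/2-\delta
\end{equation}
on the closure of $D^{-1}(\Delta_-)$. This closure contains the sector $\{|W|\le1,\ \theta_1\le\theta\le\pi\}$, because the curve of Step 4 separates the sector from $D^{-1}(\Delta_+)$.

Let $|W|>1$ and $\theta_1\le\theta\le\pi$. Then $Y(W)=y(W)+Y(tW)$ and $\Re y(W)<0$. Iterating, we see that \eqref{ReY} holds at $W$. Since also $\Re(1+W)^{-1}\le1/2$, we get $\partial_su\le-\delta$. Each ray with $\theta_1\le\theta\le\pi$ therefore contains exactly one zero of $u$ with $s\ge0$. These zeros continue $\gamma$ smoothly up to $\theta=\pi$, and $\gamma(\pi)>0$.

Reflection in the real axis closes the curve. It lies inside the disc for $|\theta|<\theta_1$, and $\theta_1>\varphi$. So the arcs $t^{-l}S$ are outside it.
\end{proof}

\subsection{Descent contours for the walls}

We prove Proposition \ref{contours} for $i=2$. Write $W_2=-\rho=-e^{s_0}$ and $u=u_2$. Then \eqref{partials} holds with $D_2$ and $h_2$, and
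\[
u(W)=(c-h_2)\log|W|+\tau\log\Bigl|\frac{1+tW}{1+W}\Bigr|-\int\log|W-z|\,d\mu(z)+\mathrm{const}.
\]
This function is continuous and superharmonic in the upper half-plane. It tends to $-\infty$ at infinity, since $h_2>0$.

\textbf{Step 1: $u>0$ on the circle $|W|=\rho$, except at $W_2$.} It suffices to show that $\Im D_2>0$ there for $0<\theta<\pi$. For $W=e^{s+\ii\theta}$ with $s<0$, put
\[
\zeta=W+W^{-1},\qquad d_\theta(s)=|\zeta+2|=2(\cosh s+\cos\theta).
\]
By \eqref{robertson},
\[
\Im\bigl(WD_1'(W)\bigr)=\frac{2|\sinh s|\sin\theta}{d_\theta(s)^2}\Bigl(\int\frac{|\zeta+2|^2}{|\zeta-a|^2}\,d\kappa(a)-\tau\Bigr).
\]
Since $|\zeta-a|\le d_\theta+a+2$ and $d_\theta\ge d_\pi$, the integral is at least
\[
r(s)=\int\Bigl(\frac{d_\pi(s)}{d_\pi(s)+a+2}\Bigr)^2d\kappa(a),
\]
with equality at $\theta=\pi$. Integrating along the ray, we obtain
\[
\frac{\Im D_2(\rho e^{\ii\theta})}{2\sin\theta}\ \ge\ \int_{s_0-\epsilon}^{s_0}\frac{|\sinh s|}{d_\pi(s)^2}\,\bigl(r(s)-\tau\bigr)\,\frac{d_\pi(s)^2}{d_\theta(s)^2}\,ds .
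\]
As $\theta\to\pi$ this becomes an equality, and the left side tends to zero because $D_2'(W_2)=0$. So the integral without its last factor vanishes. Both $r$ and $d_\pi^2/d_\theta^2$ are strictly decreasing in $s<0$. By Chebyshev's integral inequality, the full integral is positive.

We take $\Gamma_W$ to be this circle, modified near $W_2$ within $\{u>0\}$ so that it leaves at the angles $\pm2\pi/3$.

\textbf{Step 2: $u$ decreases along the upper half of $S$.} For $W=e^{\ii\theta}$ with $0<\theta\le\varphi$, \eqref{jfun} and \eqref{ImY} give
\[
\Im D_2(W)\ge(1-\tau)\Im\bigl(\xi(W)-\xi(tW)\bigr)>0 .
\]

\textbf{Step 3: the contour $\Gamma_Z$.} Let $\mathcal N$ be the component of $\{u<0,\ \Im W>0\}$ that leaves $W_2$ at angle $\pi/3$ to the outward radial direction. By Step 1 it lies in $\{|W|>\rho\}$. It has a real boundary point $x_0$ with $u(x_0)<0$. This follows from the minimum principle if $\mathcal N$ is bounded, and from the behavior at infinity otherwise.

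By Lemma \ref{critical}, $D_2\ge h_2$ on $(-1,1)$. With Step 1 this gives $u\ge0$ on $[-1,-\rho]\cup[\rho,1]$. Hence $|x_0|>1$, and we may assume $x_0\ne-1/t$.

By Step 2, $\mathcal N\cap S$ is empty or is a single arc whose endpoint $e^{\ii\varphi}$ lies inside $\mathcal N$. Removing such a slit does not disconnect $\mathcal N$. So there is a simple path in $\mathcal N\setminus S$ from $W_2$ to $x_0$ that starts at the angle $\pi/3$. Let $\Gamma_Z$ be the union of this path and its mirror image.

This loop meets the real axis only at $W_2$ and $x_0$. If $x_0<-1$, it encloses $-1$ but neither $S$ nor $\Gamma_W$. If $x_0>1$, it encloses $S$ and $\Gamma_W$ but not $-1$. In both cases, orienting it with $-1$ on the right makes $\Im w$ increase at $W_2$, as in \eqref{airy}. This completes the proof of Proposition \ref{contours}. \qed

\end{document}
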